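\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\mathbf e}
\newcommand{\ep}{\epsilon}
\newcommand{\tf}{\tilde f}

\title{Dimension of unions of fractal subsets of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma$ be a nondegenerate curve in $\R^d$. From each member of an $\alpha$-dimensional family of curves $x+t\gamma$, keep a subset of Hausdorff dimension $\beta$. We prove that the union of these subsets has dimension at least $\alpha+\beta$ if $\alpha\le (d-1)\beta$. The case $\beta=1$ contains a theorem of Ham, Ko, Lee, and Oh. If the subsets also have packing dimension $\beta$, the range extends to $\alpha\le\sum_{j=1}^{d-1}\min\{j\beta,1\}$, which is optimal for $\beta\ge1/2$. In the plane we obtain a bound for every $\alpha$, which proves the circular Furstenberg conjecture of Green, Harris, Ou, Ren, and Tammen.
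\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be a compact interval and let $\gamma:I\to\R^d$, $d\ge2$, be a smooth curve which is nondegenerate:
\[
\det\begin{pmatrix}\gamma'(s)&\cdots&\gamma^{(d)}(s)\end{pmatrix}\ne0,\qquad s\in I.
\]
Given $F\subset\R^d\times(0,\infty)$ and a family $\A=(A_z)_{z\in F}$ of subsets of $I$, put
\[
\Gamma(F,\A)=\bigcup_{z=(x,t)\in F}\big(x+t\gamma(A_z)\big).
\]
We seek lower bounds for the Hausdorff dimension $\dim_H\Gamma(F,\A)$. No measurability is assumed.

The case of whole curves, $A_z=I$, is well understood. For circles it was studied by Marstrand \cite{Ma}, Wolff \cite{Wo}, and K\"aenm\"aki--Orponen--Venieri \cite{KOV}. For $d\ge3$, Ham--Ko--Lee--Oh \cite[Theorem 1.1]{HKLO} proved that the union has dimension at least $\alpha+1$ if $\dim_HF>\alpha$ and $0<\alpha\le d-1$. They used a local smoothing estimate, which has since been sharpened by Gan--Maldague--Oh \cite{GMO}. A related projection theorem is due to Gan--Guo--Wang \cite{GGW}.

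If we only know that $\dim_HA_z\ge\beta$, the problem is of Furstenberg type. For lines in the plane it was solved by Ren--Wang \cite{RW}, building on Orponen--Shmerkin \cite{OS}. For circles, F\"assler--Liu--Orponen \cite{FLO} obtained the bound $\alpha+\beta$ when $\alpha\le\beta$, and Zahl \cite{Za} extended this to other planar families. Our first result gives this bound in every dimension.

\begin{thm}\label{main}
Let $d\ge2$, $0<\beta\le1$, and $0<\alpha\le(d-1)\beta$. If $\dim_HF\ge\alpha$ and $\dim_HA_z\ge\beta$ for all $z\in F$, then
\begin{equation}\label{sum}
\dim_H\Gamma(F,\A)\ge\alpha+\beta.
\end{equation}
\end{thm}

Taking $\beta=1$ recovers \cite[Theorem 1.1]{HKLO}. The bound \eqref{sum} cannot be increased. Indeed, if every $A_z$ equals a set $A$ of packing dimension $\dim_PA=\beta$, then $\dim_H\Gamma(F,\A)\le\dim_H(F\times A)\le\dim_HF+\beta$.

\subsection*{The range of $\alpha$}
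When $\beta<1$, \eqref{sum} does not hold for all $\alpha\le d-1$. For the moment curve it can fail as soon as $\alpha$ exceeds
\[
\alpha_d(\beta)=\sum_{j=1}^{d-1}\min\{j\beta,1\};
\]
see Proposition \ref{sharp}. We reach this threshold when the Hausdorff and packing dimensions of the sets $A_z$ agree. Nothing more is required of $F$.

\begin{thm}\label{regular}
Let $d\ge2$, $0<\beta\le1$, and $0<\alpha\le\alpha_d(\beta)$. If $\dim_HF\ge\alpha$ and $\dim_HA_z=\dim_PA_z=\beta$ for all $z\in F$, then \eqref{sum} holds.
\end{thm}

If $\beta\ge1/2$ or $d=2$, then $\alpha_d(\beta)=d-2+\beta$, and Proposition \ref{sharp} shows that the range is optimal even within this class of sets. By contrast, for lines in the plane, the different assumption of uniform perfectness gives \eqref{sum} for all $\alpha\le1$ \cite{OS2,CSWZ}.

For $d\ge3$ two questions remain open. We do not know whether the packing assumption in Theorem \ref{regular} can be dropped when $\beta<1$, or whether its range is optimal when $\beta<1/2$.

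\subsection*{Circular Furstenberg sets}
In the plane we treat every $\alpha$, with no regularity assumption.

\begin{thm}\label{plane}
Let $d=2$, $0<\beta\le1$, and $0<\alpha\le3$. If $\dim_HF\ge\alpha$ and $\dim_HA_z\ge\beta$ for all $z\in F$, then
\[
\dim_H\Gamma(F,\A)\ge\min\Big\{\alpha+\beta,\ \frac{\alpha+5\beta}3,\ 1+\beta\Big\}.
\]
\end{thm}

For the unit circle this is the circular Furstenberg conjecture of Green--Harris--Ou--Ren--Tammen \cite{GHORT}. It was known for $\alpha\le\beta$ by \cite{FLO}, and for $\alpha\ge3-2\beta$ by recent work of Xie \cite{Xie}. Theorem \ref{plane} settles the remaining range. We do not claim that the middle term is sharp.

\subsection*{Branching functions}
We record the entropy of an incidence configuration with respect to a $(d+2)$-parameter family of boxes adapted to the osculating flag of $\gamma$. This gives a submodular function. Such multi-parameter branching functions were used for points and lines by Cohen--Pohoata--Zakharov \cite{CPZ}. We show that submodularity forces linear blow-ups at almost every point of certain two-dimensional faces of the domain. At these points the theorem of Ren and Wang compares consecutive slopes, and we integrate the resulting inequalities along suitable paths. The splitting of scales in Section \ref{sec-plane} follows the division into regular and semi-well-spaced ranges in \cite{RW}.

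\subsubsection*{Organization of the paper}
Section \ref{sec-main} constructs the branching function and contains the proofs of Theorems \ref{main} and \ref{regular}. Theorem \ref{plane} is proved in Section \ref{sec-plane}. The examples are in Section \ref{sec-sharp}.

\section{Proof of Theorems \ref{main} and \ref{regular}}\label{sec-main}

All our bounds are continuous in $\alpha$, so we may assume that $F$ lies in a compact subset of $\R^d\times(0,\infty)$. After cutting $I$ into finitely many intervals, passing to a subset of $F$, permuting coordinates, and reparametrizing, we may also assume that $\gamma_1(s)=s$.

\subsection{Boxes}
For $\omega=(z,s)=(x,t,s)$, write $y=x+t\gamma(s)$. Put $V_0(s)=(\gamma(s),-1)$ and $V_j(s)=(\gamma^{(j)}(s),0)$ for $1\le j\le d$. These vectors form a basis of $\R^{d+1}$, and
\begin{equation}\label{taylor}
V_l(s')=\sum_{j=l}^d\frac{(s'-s)^{j-l}}{(j-l)!}V_j(s)+O(|s'-s|^{d+1-l}),
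\end{equation}
where the error lies in the span of $V_2(s),\dots,V_d(s)$. For a second point $\omega'$, define coefficients by
\begin{gather*}
z'-z=\sum_{j=0}^d\xi_jV_j(s),\qquad y'-y=\sum_{j=1}^d\eta_j\gamma^{(j)}(s),\\
\gamma(s')-\gamma(s)=(s'-s)\sum_{j=1}^d\kappa_j\gamma^{(j)}(s).
\end{gather*}
Here $\kappa_1=1$ and $|\kappa_j|\lesssim|s'-s|^{j-1}$. Since $\eta_j-\xi_j=t'(s'-s)\kappa_j$, we can set
\[
\zeta_j=\xi_j-\kappa_j\xi_1=\eta_j-\kappa_j\eta_1,\qquad 2\le j\le d.
\]

Let $\K$ be the set of $P=(q;r_0,\dots,r_d)\in[0,1]^{d+2}$ such that
\[
r_1\le r_0+q,\qquad r_2\le r_1+q,\qquad r_j\le r_{j+1}\le r_j+\min\{q,r_1\}\quad(2\le j<d).
\]
It is convex and closed under the coordinatewise maximum $\vee$. We denote the coordinate vectors by $\e_q,\e_0,\dots,\e_d$. For $P\in\K$, small $\delta>0$, and $\lambda\ge1$, the \emph{box} $\lambda R_P(\omega)$ consists of the $\omega'$ with
\[
|\eta_1|\le\lambda\delta^q,\quad|\xi_0|\le\lambda\delta^{r_0},\quad|\xi_1|\le\lambda\delta^{r_1},\quad|\zeta_j|\le\lambda\delta^{r_j}\quad(2\le j\le d).
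\]
By the two formulas for $\zeta_j$, these conditions are equivalent, up to constants, to
\begin{align}
&|s'-s|\lesssim\delta^q,\quad|\xi_j|\lesssim\delta^{r_j}\ (j\ge0),&&\text{if }q\le r_1,\label{xbox}\\
&|s'-s|\lesssim\delta^{r_1},\ |t'-t|\lesssim\delta^{r_0},\ |\eta_1|\lesssim\delta^q,\ |\eta_j|\lesssim\delta^{r_j}\ (j\ge2),&&\text{if }q\ge r_1.\label{ybox}
\end{align}
By \eqref{taylor}, the parallelepipeds appearing here change only by bounded factors when $s$ moves by $O(\delta^{\min\{q,r_1\}})$.

If $q\le r_1$, cut $I$ into intervals of length $\delta^q$. Over the interval with left endpoint $s_0$, tile the $z$-space by the parallelepiped spanned by the vectors $\delta^{r_j}V_j(s_0)$. If $q>r_1$, do the same in the variables $(y,t)$ according to \eqref{ybox}. This gives a partition $\mathcal D_P$ with three properties. The cell containing $\omega$ lies in $C_0R_P(\omega)$. A box $\lambda R_P(\omega)$ meets $O(\lambda^{C})$ cells. If $P+\ep\e_i\in\K$, then a cell of $\mathcal D_P$ meets $O(\delta^{-\ep})$ cells of $\mathcal D_{P+\ep\e_i}$.

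\subsection{The branching function}

\begin{prop}\label{branch}
Suppose that $\dim_HF\ge\alpha>0$, $\dim_HA_z\ge\beta>0$ for all $z\in F$, and $D>\dim_H\Gamma(F,\A)$. There are a sequence of scales $\delta\to0$, probability measures $\nu$ with finite supports $\Omega$, and a Lipschitz function $f:\K\to[0,\infty)$ such that, for each fixed $C\ge C_0$,
\begin{equation}\label{uniform}
\nu(CR_P(\omega))=\delta^{f(P)+o(1)}
\end{equation}
uniformly in $P\in\K$ and $\omega\in\Omega$. Moreover:
\begin{enumerate}
\item $f$ is nondecreasing and $1$-Lipschitz in each coordinate, and
\begin{equation}\label{sub}
f(P)+f(Q)\ge f(P\vee Q)+f(R)\qquad\text{if }R\le P,Q.
\end{equation}
\item $f(0;a,\dots,a)\ge\alpha a$ and $f(1;0,0,1,\dots,1)\le D$.
\item $g(q):=f(q;1,\dots,1)-f(0;1,\dots,1)\ge\beta q$. Equality holds for every $q$ if $\dim_PA_z=\beta$ for all $z$.
\end{enumerate}
\end{prop}

\begin{proof}
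Fix a large $n$, and let $\alpha'=\alpha-1/n$, $\beta'=\beta-1/n$. Passing to subsets, we may assume that $\mathcal H^{\alpha'}_\infty(F)>0$ and that $\mathcal H^{\beta'}_\infty(A_z)$ is bounded below uniformly. Under the packing assumption we may also arrange that each $A_z$ is covered by $C_nr^{-\beta-1/n}$ intervals of length $r$, for all $r\le1$.

Cover $\Gamma(F,\A)$ by arbitrarily small dyadic cubes $Q$ with $\sum\ell(Q)^D\le1$. Let $E_k$ be the union of those of side $2^{-k}$. By countable subadditivity, used twice, there is a $k$ such that
\[
\mathcal H^{\beta'}_\infty(\{s\in A_z:x+t\gamma(s)\in E_k\})\gtrsim_nk^{-2}
\]
for all $z$ in a set of $\mathcal H^{\alpha'}_\infty$-content $\gtrsim_nk^{-2}$. Put $\delta=2^{-k}$; it can be taken as small as we like in terms of $n$.

The discrete Frostman lemma \cite[Proposition A.1]{FO} says that a set of $\mathcal H^u_\infty$-content $\kappa$ contains a $\delta$-separated set of $\gtrsim\kappa\delta^{-u}$ points, with $\lesssim(r/\delta)^u$ points in each ball of radius $r\ge\delta$. Apply it in $z$, and then in $s$ for each chosen $z$. We get a set $\Omega^0$ of $\delta^{-\alpha-\beta+o(1)}$ pairs $(z,s)$.

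Let $\K_n=\K\cap n^{-1}\Z^{d+2}$. Dyadic pigeonholing gives $\Omega^1\subset\Omega^0$ with $\#\Omega^1\ge\delta^{o(1)}\#\Omega^0$ and numbers $m_P$, $P\in\K_n$, such that each cell of $\mathcal D_P$ meeting $\Omega^1$ contains between $m_P$ and $2m_P$ points of $\Omega^0$. Repeatedly delete from $\Omega^1$ any such cell with fewer than $m_P\#\Omega^1/(2\#\K_n\#\Omega^0)$ remaining points. At least half of $\Omega^1$ survives. Call this set $\Omega$, and let $\nu$ be its uniform measure.

Let $H$ denote entropy with respect to $\nu$. The functions $H(\mathcal D_P)/\log(1/\delta)$ are uniformly Lipschitz in $P$ up to $o(1)$. So they converge uniformly to some $f$ along a subsequence. For $P\in\K_n$, \eqref{uniform} holds by construction. It follows for all $P$, since rounding all coordinates up to $n^{-1}\Z$ preserves $\K$.

A cell of the common refinement of $\mathcal D_P$ and $\mathcal D_Q$ meets $O(1)$ cells of $\mathcal D_{P\vee Q}$. Hence \eqref{sub} follows from submodularity of entropy, and the rest of (1) follows from the properties of $\mathcal D_P$. A box of type $(q;a,\dots,a)$, $q\le a$, is given by $|z'-z|\lesssim\delta^a$, $|s'-s|\lesssim\delta^q$. A box of type $(1;0,0,1,\dots,1)$ is given by $|y'-y|\lesssim\delta$. Thus $f(0;1,\dots,1)=\alpha$, and (2) and (3) follow from the construction of $\Omega^0$.
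\end{proof}

It remains to bound $f(1;0,0,1,\dots,1)$ from below. We often use \eqref{sub} in the following form. If $P\le P'$, $P+w\in\K$, and $w\ge0$ is supported on coordinates in which $P$ and $P'$ agree, then
\begin{equation}\label{dimin}
f(P'+w)-f(P')\le f(P+w)-f(P).
\end{equation}

\subsection{Inequalities for slopes}
A family $\mathcal P$ of dyadic $\Delta$-cubes is a \emph{$(\Delta,u,K)$-set} if at most $Kr^u\#\mathcal P$ of them meet any ball of radius $r\in[\Delta,1]$. A $\Delta$-tube is the union of the lines whose slope and intercept lie in a dyadic $\Delta$-square. We identify it with that square.

\begin{thm}[{\cite[Theorem 4.1]{RW}}]\label{RWthm}
Let $0<u\le1$, $0<v\le2$, and $\ep>0$. There is $\eta>0$ such that the following holds for small $\Delta$. Let $\mathcal P$ be a $(\Delta,v,\Delta^{-\eta})$-set in $[0,1]^2$. Suppose each square of $\mathcal P$ meets all tubes in a $(\Delta,u,\Delta^{-\eta})$-set of $\sim M$ tubes of bounded slope. Then the total number of tubes is $\gtrsim M\Delta^{-\min\{v,(u+v)/2,1\}+\ep}$.
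\end{thm}

We apply this on certain surfaces in $\K$. Fix a \emph{ceiling} $0<c_2\le\dots\le c_d\le1$. For $(q,r_1)\in(0,1)^2$ such that $\min\{q,r_1\}$ exceeds every $c_{j+1}-c_j$, put
\begin{equation}\label{surface}
r_j=\min\big\{c_j,\ r_1+q+(j-2)\min\{q,r_1\}\big\},\qquad2\le j\le d.
\end{equation}
The surface of \emph{type I} is given by $r_0=r_1-q>0$. A surface of \emph{type II} is given by fixing $r_0$ and requiring $r_1<r_0+q$. We discard the finitely many lines on which the two entries of a minimum are equal.

Let $k\in\{1,\dots,d\}$ be maximal such that $r_j<c_j$ for $2\le j\le k$. The \emph{active} coordinates are $q,r_1,\dots,r_k$, together with $r_0$ in type I. A vector $h$ is a \emph{slope} at $P$ if
\[
\ep^{-1}\big(f(P+\ep w)-f(P)\big)\to h\cdot w
\]
along some sequence $\ep\downarrow0$, locally uniformly for $w$ supported on the active coordinates and pointing into $\K$. We call $P$ \emph{good} if every sequence $\ep\downarrow0$ has a subsequence which produces a slope. The entries of a slope lie in $[0,1]$.

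\begin{lem}\label{local}
On each of these surfaces almost every point is good, and the slopes satisfy the following.
\begin{enumerate}
\item If $q<r_1$, $h_q>0$, $h_j>0$, and $r_j,r_{j+1}$ are active, then $h_{j+1}\ge\min\{1,h_j+h_q\}$.
\item If $q>r_1$ and $h_q,h_1>0$, then $h_j\ge\min\{1,h_q+(j-1)h_1\}$ for $2\le j\le k$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\sigma=\min\{q,r_1\}$, $u_1=\max\{q,r_1\}$, and $u_j=r_j$ for $j\ne1$. We use these coordinates, and index slopes accordingly. Freeze the inactive coordinates and let $N$ be the number of active ones. Locally $\K$ is the cone $\{u_{j+1}\le u_j+\sigma\}$ in $\R^N$, and the surface is the plane $\Pi$ on which all these inequalities are equalities.

\emph{Good points.} If $N=2$, use Rademacher's theorem. Let $N\ge3$. By \eqref{sub}, each $-\partial_l\partial_mf$, $l\ne m$, is a positive measure in the interior of the cone. Let $\mathfrak m$ be their sum. The vectors $a=(1;1,2,\dots,N-1)$ and $b=(0;1,\dots,1)$ lie in $\Pi$, and
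\[
\sum_{l<m}a_la_m\Big(\frac{b_l}{a_l}-\frac{b_m}{a_m}\Big)^2\partial_l\partial_m=(a\cdot\nabla)\sum_l\frac{b_l^2}{a_l}\partial_l-(b\cdot\nabla)^2.
\]
All coefficients on the left are positive. Apply this identity to $f$ and test against $\chi_1\chi_2$, where $\chi_1$ is a fixed bump function on $\Pi$, and $0\le\chi_2\le1$ is a function on $\Pi^\perp$ supported in the open cone and in the $\ep$-ball. Integrate by parts once along $\Pi$. Since $\nabla f$ is bounded, the $\ep$-neighborhood of a compact piece of the surface has $\mathfrak m$-measure $O(\ep^{N-2})$. So the integral of $\ep^{1-N}\mathfrak m(B(P,\ep))$ over that piece is $O(\ep)$. Summing over dyadic $\ep$ gives
\[
\ep^{1-N}\mathfrak m(B(P,\ep))\to0\quad\text{for almost every }P.
\]

Take such a $P$ at which $f|_\Pi$ is differentiable. Let $G$ be a subsequential limit of $\ep^{-1}(f(P+\ep\,\cdot)-f(P))$. Its mixed derivatives vanish in the convex cone, so $G(w)=\sum_lG_l(w_l)$ with each $G_l$ Lipschitz on $\R$. Also, $G$ is linear on $\Pi$, and the coordinates are pairwise linearly independent on $\Pi$. Take differences on $\Pi$ along the kernels of all coordinates except $w_l$. This shows that all differences of $G_l$ of order $N-1$ vanish. Hence $G_l$ is a Lipschitz polynomial, and $G$ is linear.

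\emph{The inequalities.} It suffices to prove $h_{j+1}\ge\min\{1,h_j+h_\sigma\}$ when $h_j,h_\sigma>0$. Choose $w$ with $w_\sigma=0$, $w_{j+1}=w_j$, and $w_{l+1}=w_l-2$ for the other active pairs. Put $Q=P+\ep w$. From now on $\sigma,u_l$ denote the coordinates of $Q$. For small $\ep$,
\[
Q(a,b,c)=Q+\ep(a\e_\sigma+b\e_j+c\e_{j+1})\in\K\qquad\text{if }a,b,c\in[0,1],\ c\le a+b.
\]
Let $\Delta=\delta^\ep$ and $R=C_0R_Q(\omega_0)$, where $\omega_0\in\Omega$. For $\omega\in R$ write $s-s_0=\theta\delta^\sigma$. Write also
\[
z-z_0=\sum v_l\delta^{u_l}V_l(s_0)\ \text{ if }q<r_1,\qquad y-y_0=\sum v_l\delta^{u_l}\gamma^{(l)}(s_0)\ \text{ if }q>r_1.
\]
Then $\theta,v_l=O(1)$. By \eqref{taylor}--\eqref{ybox}, inside $R$ a box of type $Q(a,b,c)$ is described by
\[
|\theta'-\theta|\lesssim\Delta^a,\qquad|v_j'-v_j|\lesssim\Delta^b,\qquad|v_{j+1}'-v_{j+1}-\theta(v_j'-v_j)|\lesssim\Delta^c.
\]
Indeed, the terms of index $l<j$ contribute $O(\Delta^2)$ because $u_j\le u_{j-1}+\sigma-2\ep$, and the Taylor remainder contributes $O(\delta^\sigma)$.

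Fix $\eta>0$. Take $\ep$ small in the sequence defining $h$, and then $\delta$ small. Put $e=ah_\sigma+bh_j+ch_{j+1}$. By \eqref{uniform}, each of these boxes has mass at most $\Delta^{e-\eta}$ for the normalized restriction of $\nu$ to $R$, and $\Delta^{-e-\eta}$ of them cover $\Omega\cap R$.

Associate to $\omega$ the point $(v_j,v_{j+1})$ and the line through it of slope $\theta$. Let $v=h_j+h_{j+1}$. The bounds for $(0,b,b)$ show that the $\Delta$-squares of mass at least $\Delta^{v+2\eta}$ form a $(\Delta,v,\Delta^{-O(\eta)})$-set. The bounds for $(a,1,1)$ and the discrete Frostman lemma give, through each of these squares, a $(\Delta,h_\sigma,\Delta^{-O(\eta)})$-set of $\sim\Delta^{-h_\sigma+4\eta}$ tubes. The bound for $(1,0,1)$ shows that there are $O(\Delta^{-h_\sigma-h_{j+1}-\eta})$ tubes in all. Apply Theorem \ref{RWthm} after a fixed rescaling, and let $\eta\to0$. We get
\[
h_{j+1}\ge\min\{h_j+h_{j+1},\ (h_\sigma+h_j+h_{j+1})/2,\ 1\}.
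\]
Since $h_j>0$, the claim follows.
\end{proof}

\subsection{Integration along paths}
For $0\le\rho\le b\le1$, put
\[
c_j(b)=\min\{1,b+(j-1)\rho\}\quad(0\le j\le d),\qquad g_b(q)=f(q;c(b))\quad(q\ge\rho).
\]
Let $\tau\ge0$ and $\tau+\rho\le p\le b$. Define a path $P(q)\in\K$, $\rho\le q\le b$, by
\[
r_0=\tau,\qquad r_1(q)=\min\{\tau+q,p\},
\]
with $r_2(q),\dots,r_d(q)$ given by \eqref{surface} for the ceiling $c_j(b)$. Each $r_j(q)$ is concave and nondecreasing.

We say that $r_i$ is \emph{$\theta$-rich} at $T$ if $f(T+\ep\e_i)-f(T)>\theta\ep$ for all small $\ep>0$. \emph{Rich} means $0$-rich. Put
\[
\phi_j=\min\{1,(j-1)\beta\},\qquad\psi_j=\min\{1,j\beta\}.
\]

\begin{lem}\label{path}
Let $\rho\le q_1\le q_2\le b$ and $T=P(q_2)$. Assume that $r_0$ is rich at $T$, unless $q_1\ge p-\tau$. Assume that $r_1$ is $\theta$-rich at $T$, unless $q_2\le p-\tau$ or $p=b$. Then
\[
f(T)-f(P(q_1))\ge g_b(q_2)-g_b(q_1)+\sum_{j=1}^d\int_{q_1}^{q_2}w_j\,r_j'(q)\,dq
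\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $\theta=0$ and $w_j=g'(q)$;
\item[(b)] $g(q)\equiv\beta q$, $\theta=0$, $q_2\le p$, and $w_j=\phi_j$;
\item[(c)] $g(q)\equiv\beta q$, $\theta=\beta$, and $w_j=\psi_j$.
\end{enumerate}
\end{lem}

\begin{proof}
By continuity it suffices to prove the corresponding inequality on each compact interval $J\subset(q_1,q_2)$ not containing $p-\tau$.

Suppose $J$ lies below $p-\tau$. By richness, there are sets of positive measure of $\tau'>\tau$, arbitrarily near $\tau$, on which $\tau'\mapsto f(T+(\tau'-\tau)\e_0)$ has positive derivative. Replace $\tau$ by such a $\tau'$ in the path over $J$. The new path lies on a surface of type I, and by Fubini's theorem we can choose $\tau'$ so that almost all its points are good. These points lie below both $T+(\tau'-\tau)\e_0$ and $(q;c(b))$. So \eqref{dimin} gives $h_0>0$ and $h_q\ge g_b'(q)\ge g'(q)$ almost everywhere.

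Suppose $J$ lies above $p-\tau$ and $p<b$. We increase $p$ slightly in the same way. This gives a path on a surface of type II along which $h_1>\theta$ and $h_q\ge g_b'(q)\ge g'(q)$.

In both situations Lemma \ref{local} gives $h_j\ge w_j$ for every $j$ with $r_j'>0$. (In case (a) this is trivial where $g'=0$.) The derivative of $f$ along the path is $h_q+\sum h_jr_j'$. Integrate, and let the perturbation tend to zero.

Finally, if $J$ lies above $p-\tau$ and $p=b$, then only $q$ moves, and \eqref{dimin} suffices.
\end{proof}

We also need the following consequence of integration by parts. If $G$ is Lipschitz, $G(0)=0$, and $G(q)\ge uq$, and if $r$ is Lipschitz, concave, and nondecreasing, then
\begin{equation}\label{parts}
\int_0^bG'r'\,dq\ge u\,(r(b)-r(0)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Put $B(\tau,p)=f(1;\tau,p,1,\dots,1)$. Choose $0\le\tau\le p\le1$ with $B(\tau,p)=B(0,0)$ and $\tau+p$ maximal. Maximality gives the richness assumptions of Lemma \ref{path}(a), with $\rho=q_1=0$ and $b=q_2=1$. Since $P(0)=(0;\tau,\dots,\tau)$, that lemma and \eqref{parts} give
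\[
D\ge B(0,0)\ge\alpha\tau+\beta+(d-1)\beta(1-\tau)\ge\alpha+\beta.\qedhere
\]
\end{proof}

\subsection{Equal Hausdorff and packing dimensions}
In this subsection $g(q)=\beta q$, and $B$ is as in the last proof. When $q>r_1$, Lemma \ref{local}(2) gives little more than $h_j\ge\beta$, whereas we need $\phi_j$. The next lemma recovers the difference by comparing two paths.

\begin{lem}\label{twopaths}
Let $p$ be the largest number with $B(0,p)=B(0,0)$, and let $p_j=\min\{1,jp\}$. Then
\[
B(0,p)\ge f(p;0,p,p_2,\dots,p_d)+\beta(1-p)+\sum_{j=2}^d\phi_j(1-p_j).
\]
\end{lem}

\begin{proof}
We may assume $p<1$. By continuity it suffices to prove the inequality with $p$ replaced by numbers $\rho$ arbitrarily near $p$. For $\rho\le a\le1$, define
\begin{gather*}
X(a)=f(\rho;c(a)),\quad Y(a)=f(a;0,\rho,c_2(a),\dots,c_d(a)),\quad W(a)=f(a;c(a)),\\
M=W-Y,\qquad L=X-M.
\end{gather*}
Thus $M\ge0$ and $M(\rho)=0$. The points defining $X$ and $Y$ lie on surfaces of types I and II, with ceiling $1$ and the same index $k=k(a)$. Choose $\rho>p$ such that $\partial_pB(0,\rho)>0$ and both points are good for almost every $a$. For $x\le\beta$, put
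\[
S_k(x)=\sum_{j=2}^k\max\big\{\beta,\min\{1,x+(j-1)\beta\}\big\}.
\]

\emph{Step 1: $L'\ge S_k(M')$ almost everywhere on $\{M'\le\beta\}$.}
Take slopes $h$ and $h'$ at the two points, along a common sequence. By \eqref{dimin}, $h_q,h_q'\ge\beta$ and $h_1'>0$. Hence $h_j'\ge\beta$ for $2\le j\le k$. We have $X'=\sum_{j=0}^kh_j$ and $Y'=h_q'+\sum_{j=2}^kh_j'$. Moreover,
\[
W'\le h_0+h_1+h_q'+\sum_{j=2}^k\min\{h_j,h_j'\}.
\]
To see this, increase the coordinates of $(a;c(a))$ by $\ep$, one at a time. By \eqref{dimin}, each increment is at most the corresponding one at the first point shifted by $\ep\e_q$, or at the second point shifted by $\ep\e_1$. Writing $x=M'$, we obtain
\[
L'\ge\sum_{j=2}^k\max\{h_j,\beta\},\qquad x\le h_0+h_1-\sum_{j=2}^k(\beta-h_j)_+.
\]

It remains to show $h_j\ge\min\{1,x+(j-1)\beta\}$ for $1\le j\le k$. If $h_0>0$, then $h_j\ge\psi_j$ by Lemma \ref{local}, which suffices. If $h_0=0$, the last display gives the claim up to and including the first index with $h_j>0$. Lemma \ref{local} gives it for the later indices.

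\emph{Step 2: the remaining scales.}
Define
\[
\hat M(a)=\min_{\rho\le a'\le a}\{M(a')+\beta(a-a')\}\ge0.
\]
Almost everywhere on $\{\hat M=M\}$ we have $M'=\hat M'\le\beta$. On a complementary interval $(a_0,a_1)$ we have $M(b)>\hat M(b)=M(a_0)+\beta(b-a_0)$. We claim that for every $b\in(a_0,a_1)$ there is $a\in[a_0,b)$ with
\begin{equation}\label{jump}
L(b)-L(a)\ge\sum_{j=2}^d\psi_j\,(c_j(b)-c_j(a))=\int_a^bS_{k(a')}(\beta)\,da'.
\end{equation}

Put $B_b(\tau,\pi)=f(b;\tau,\pi,c_2(b),\dots,c_d(b))$. By \eqref{sub},
\begin{equation}\label{compare}
B_b(a-\rho,a)\le Y(b)+M(a)\qquad(\rho\le a\le b),
\end{equation}
with equality at $a=b$. Minimize $B_b(\tau,\pi)-\beta\pi$ over $a_0\le\tau+\rho\le\pi\le b$. Take a minimizer with $\tau+\pi$ maximal, and let $a=\tau+\rho$. Comparing \eqref{compare} at $a_0$ and at $b$ shows that $a<b$. Lemma \ref{path}(c), with $\pi$ in place of $p$, $q_1=\rho$, and $q_2=b$, gives
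\[
B_b(\tau,\pi)-X(a)\ge W(b)-X(b)+\beta(\pi-a)+\sum_{j=2}^d\psi_j\,(c_j(b)-c_j(a)).
\]
By minimality and \eqref{compare}, $B_b(\tau,\pi)\le Y(b)+M(a)+\beta(\pi-a)$. This proves the claim.

The smallest $a\ge a_0$ satisfying \eqref{jump} must be $a_0$, since otherwise the claim could be applied again. Together with Step 1, this gives
\begin{equation}\label{integrated}
L(1)-L(\rho)\ge\int_\rho^1S_{k(a)}(\hat M'(a))\,da.
\end{equation}

\emph{Step 3: a supporting line.}
Let $\lambda_1=0$ and $\lambda_k=(\phi_k-\beta)/\beta$ for $k\ge2$. We claim that
\[
S_k(x)\ge S_k(0)+\lambda_kx\qquad(x\le\beta).
\]
Let $k\ge2$. On $[0,\beta]$ the function $S_k$ is concave, and $S_k(\beta)-S_k(0)=\psi_k-\beta\ge\lambda_k\beta$. For $x<0$,
\[
S_k(0)-S_k(x)\le\int_\beta^{\phi_k}\#\big(\beta\Z\cap(y,y+|x|)\big)\,dy\le\lambda_k|x|.
\]
The last inequality holds because the integrand has period $\beta$ and mean $|x|/\beta$, and is nondecreasing on $(0,\beta)$.

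Now $\lambda_{k(a)}$ is nonnegative and nonincreasing in $a$, while $\hat M\ge\hat M(\rho)=0$. So $\int_\rho^1\lambda_{k(a)}\hat M'\,da\ge0$, and \eqref{integrated} yields
\[
L(1)\ge f(\rho;c(\rho))+\sum_{j=2}^d\phi_j(1-c_j(\rho)).
\]
Finally, $B(0,\rho)=L(1)+W(1)-X(1)\ge L(1)+\beta(1-\rho)$ by \eqref{dimin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Let $p$ and $p_j$ be as in Lemma \ref{twopaths}, and put $T_\tau=(p;\tau,p,p_2,\dots,p_d)$. Choose the largest $\tau\le p$ with $f(T_\tau)=f(T_0)$. Then $r_0$ is rich at $T_\tau$ unless $\tau=p$. If $\tau>0$ and $p<1$, then $r_1$ is also rich there, since \eqref{sub} gives
\[
f(T_\tau+\ep\e_1)-f(T_0)\ge B(\tau,p+\ep)-B(0,p)>0.
\]
Lemma \ref{path}(b), with $\rho=q_1=0$, $b=1$, and $q_2=p$, therefore gives
\[
f(T_0)\ge\alpha\tau+\beta p+\sum_{j=2}^d\phi_j(p_j-\tau).
\]
Since $\sum_{j=2}^d\phi_j=\alpha_d(\beta)$, Lemma \ref{twopaths} implies
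\[
D\ge B(0,0)\ge\alpha\tau+\beta+\alpha_d(\beta)(1-\tau)\ge\alpha+\beta.\qedhere
\]
\end{proof}

\section{Dimension of unions of subsets of planar curves}\label{sec-plane}

In this section $d=2$, and we prove Theorem \ref{plane}. By Theorem \ref{main} and monotonicity in $\alpha$, we may assume $\beta<\alpha\le3-2\beta$.

\subsection{Preliminary reductions}
Fix $0<u<\beta$. The Lipschitz function $\rho\mapsto\min_{q\ge\rho}(g(q)-uq)$ vanishes only at $0$. It is locally constant wherever the minimum is not attained at $q=\rho$. Hence every interval $(0,\rho_0)$ contains a set of positive measure of $\rho$ such that
\[
G(q):=g(\rho+q)-g(\rho)\ge uq\qquad(0\le q\le1-\rho).
\]
Choose such a small $\rho$ for which almost every point of type I with $q=\rho$ and ceiling $1$ is good. Put $\ell=1-2\rho$ and
\[
\tf(q;r_0,r_1,r_2)=f(q+\rho;r_0,r_1+\rho,r_2+2\rho)\quad\text{on }\K\cap[0,\ell]^4.
\]
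This shift preserves our surfaces and paths. So \eqref{sub}, Lemma \ref{local}, and the case $\rho=0$ of Lemma \ref{path}(a) hold for $\tf$, with $G$ in place of $g$. Define
\begin{gather*}
X(v)=\tf(0;v,v,v),\qquad M[a,b]=\tf(b;b,b,b)-\tf(b;a,a,b),\\
L[a,b]=X(b)-X(a)-M[a,b].
\end{gather*}
Then $X(v)\ge\alpha v$ and $X(0)=O(\rho)$. By \eqref{sub}, for $a\le b\le c$,
\begin{equation}\label{super}
L[a,c]\ge L[a,b]+L[b,c],\qquad D\ge u+L[0,\ell]-O(\rho).
\end{equation}

\subsection{Semi-well-spaced ranges of scales}

\begin{lem}\label{tent}
Let $0\le a\le m\le b\le\ell$ and $X(b)-X(a)\ge u(b-a)>0$. Suppose that
\begin{align}
X(v)-X(a)&\ge(3-2u)(v-a)&&(a\le v\le m),\label{left}\\
X(b)-X(v)&<u(b-v)&&(m<v<b).\label{right}
\end{align}
Then $3L[a,b]\ge\min\{3(b-a),\ X(b)-X(a)+2u(b-a)\}$.
\end{lem}

\begin{proof}
In this proof write $L=L[a,b]$, $B(r_0,r_1)=\tf(b;r_0,r_1,b)$, and $g_b(q)=\tf(q;b,b,b)$. Thus $L=B(a,a)-X(a)-g_b(b)+g_b(0)$.

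\emph{Step 1: $B(v,v)=B(b,b)$ for $m<v<b$.}
Choose $v\le\tau\le p\le b$ with $B(\tau,p)=B(v,v)$ and $\tau+p$ maximal. Lemma \ref{path}(a) and \eqref{parts} give
\[
g_b(b)\ge B(\tau,p)\ge X(\tau)+g_b(b)-X(b)+u(b-\tau).
\]
By \eqref{right}, $\tau=b$.

\emph{Step 2: a monotone quantity.}
For $a\le v\le b$ and $0\le q\le b$, put
\[
r^v(q)=\big(\max\{a,v-2q\},\ \max\{a,v-q\},\ v\big).
\]
For a partition $\mathcal Q=\{0=q_0<\dots<q_n=b\}$, define
\begin{align}
N(v,\mathcal Q)&=X(v)-X(a)-\sum_{i=1}^n\big[\tf(q_i;r^v(q_{i-1}))-\tf(q_i;r^v(q_i))\big]\label{N1}\\
&=\tf(b;a,a,v)-X(a)-\sum_{i=1}^n\big[\tf(q_i;r^v(q_{i-1}))-\tf(q_{i-1};r^v(q_{i-1}))\big].\label{N2}
\end{align}
By \eqref{dimin}, refining $\mathcal Q$ does not increase this number. Let $N(v)=\inf_{\mathcal Q}N(v,\mathcal Q)$, which is finite since $\tf$ is Lipschitz. Then $N(a)=0$ and $N(b)\le L$.

Let $a\le v-\ep<v$. For $q'\ge q$ put
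\[
E(q',q)=\tf(q';r^v(q))-\tf(q';r^v(q)-\ep\e_2).
\]
By \eqref{dimin}, $E$ is nonincreasing in $q'$ and nondecreasing in $q$. Since $r^{v-\ep}(q)\le r^v(q)-\ep\e_2$, \eqref{dimin} and \eqref{N2} give
\[
N(v,\mathcal Q)-N(v-\ep,\mathcal Q)\ge E(b,b)+\sum_{i=1}^n\big[E(q_{i-1},q_{i-1})-E(q_i,q_{i-1})\big].
\]
Each bracket is nonnegative, and is at least $E(q_{i-1},q_{i-1})-E(q_i,q_i)$. So the right side is at least $E(q_k,q_k)$ for every $k$. Any $q$ can be inserted into $\mathcal Q$, and therefore
\begin{equation}\label{Nmono}
N(v)-N(v-\ep)\ge E(q,q)\ge0\qquad(0\le q\le b).
\end{equation}

\emph{Step 3: a scale with $N'<1$.}
Let $v_*=\sup\{v\in[a,b]:N(v)\ge v-a\}$. Monotonicity gives $N(v_*)\ge v_*-a$. If $v_*=b$, then $L\ge b-a$ and we are done. Otherwise
\[
v_*-a\le N(v)<v-a\qquad(v>v_*).
\]
So $N'<1$ on a set of positive measure in every interval $(v_*,v_*+\ep)$. Choose $v\in(v_*,b)$ arbitrarily near $v_*$ such that $N'(v)<1$ and $(q;r^v(q))$ is good for almost every $q\in(0,v-a)$. These points are of type I for $q<(v-a)/2$ and of type II afterwards.

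By \eqref{Nmono}, their slopes satisfy $h_2<1$. Since $h_q\ge G'(q)$, Lemma \ref{local} implies $h_1\le1-G'(q)$, and also $h_0\le1-G'(q)$ in type I. Compare with the point $(q+\ep;r^v(q))$ using \eqref{dimin}. We find that for $q'>q$ and $v'\ge v$,
\begin{equation}\label{Dini}
\overline\partial_i^{+}\tf\big(q';r_0^v(q),r_1^v(q),v'\big)\le1-G'(q)\quad\text{if }i\in\{0,1\}\text{ is active}.
\end{equation}
Here $\overline\partial_i^+$ is the upper right derivative in $r_i$.

Put $\Psi(q)=q-G(q)$, so $0\le\Psi(q)\le(1-u)q$. By \eqref{sub}, a joint increment in $r_0$ and $r_1$ is at most the sum of the separate increments. Integrating \eqref{Dini} therefore bounds the sum in \eqref{N1} by $2\Psi((v-a)/2)+\Psi(v-a)$. Consequently
\[
X(v)-X(a)\le N(v)+2(1-u)(v-a)<(3-2u)(v-a).
\]
By \eqref{left}, $v>m$. Step 1 now gives $M[a,b]=B(v,v)-B(a,a)$.

\emph{Step 4: two lower bounds for $L$.}
For $i=0,1$, let $q^{(i)}$ be the supremum of those $q>0$ for which $r_i^v(q)>a$ and $r_i$ is rich at $(b;r_0^v(q),r_1^v(q),b)$. Put $q^{(i)}=0$ if there are none. Where $r_i$ is not rich, the right derivative of $B$ in $r_i$ is zero. Integrating \eqref{Dini} again gives
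\begin{equation}\label{fiber}
M[a,b]\le2\Psi(q^{(0)})+\Psi(q^{(1)}).
\end{equation}

Take $q$ in one of these two sets, and write $r^v(q)=(\tau,p,v)$. Use the partition $\{0,q,b\}$ in \eqref{N1}. By \eqref{sub},
\[
v_*-a\le N(v)\le\tf(q;r^v(q))-X(a)-g_b(q)+g_b(0)-B(\tau,p)+B(a,a).
\]
That is,
\begin{equation}\label{restart}
L\ge v_*-a+\big[B(\tau,p)-\tf(q;r^v(q))-g_b(b)+g_b(q)\big].
\end{equation}

If $r_1$ is rich, apply Lemma \ref{path}(a) with $q_1=q\ge p-\tau$ and $q_2=b$. It shows that the bracket in \eqref{restart} is at least $G(b-p)-G(q)$. Since $p=v-q\ge a$, we get
\[
L\ge u(b-a)+\Psi(q)-(v-v_*).
\]

If $r_0$ is rich, then $\tau=v-2q$ and $p=\tau+q$. Let $p'\le b$ be maximal with $B(\tau,p')=B(\tau,p)$. At $(b;\tau,p',b)$ the coordinate $r_0$ is still rich, by monotonicity, and $r_1$ is rich unless $p'=b$. Apply Lemma \ref{path}(a) to the path determined by $(\tau,p')$, with $q_1=q$ and $q_2=b$. On this path $r_2'=2$ up to time $q$. By \eqref{parts}, the bracket is at least
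\[
\int_0^bG'r_2'-2G(q)\ge u(b-\tau)-2G(q).
\]
Hence
\[
L\ge u(b-a)+2\Psi(q)-(v-v_*).
\]

If $q^{(0)}=q^{(1)}=0$, then $M[a,b]=0$ and $L=X(b)-X(a)\ge u(b-a)$. Otherwise one of the two bounds gives $L\ge u(b-a)-(v-v_*)$. So in all cases the two bounds hold at $q=q^{(1)}$ and $q=q^{(0)}$, respectively. Add them, use \eqref{fiber}, and let $v\to v_*$. We obtain $2L\ge M[a,b]+2u(b-a)$. Since $L+M[a,b]=X(b)-X(a)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Let $\Lambda(v)=L[0,v]$. For almost every $v$, take a slope $h$ of $\tf$ at $(0;v,v,v)$. Then $h_q\ge u$ and $X'(v)=h_0+h_1+h_2$. By \eqref{dimin}, along the sequence defining $h$,
\[
M[v,v+\ep]\le\tf(\ep;v+\ep,v+\ep,v+\ep)-\tf(\ep;v,v,v+\ep)=(h_0+h_1)\ep+o(\ep).
\]
So $\Lambda'(v)\ge h_2$ by \eqref{super}. Lemma \ref{local} leaves three possibilities: $h_2=1$, or $h_0=h_1=0$, or $h_0\le h_1\le h_2-u$. In each of them,
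\begin{equation}\label{pointwise}
3\Lambda'(v)\ge X'(v)+2u\qquad\text{if }u\le X'(v)\le3-2u.
\end{equation}

Put $\kappa(x)=\max\{ux,(3-2u)x\}$ and
\[
\hat X(v)=\min_{0\le w\le\ell}\{X(w)+\kappa(v-w)\}.
\]
Then $\alpha v\le\hat X(v)\le X(v)$ and $u\le\hat X'\le3-2u$. Since $\kappa$ is subadditive, every minimizer $w$ lies in the closed set $Z=\{\hat X=X\}$. A minimizer for $v=0$ satisfies $(\alpha-u)w\le X(0)$, so $\min Z=O_u(\rho)$. Almost everywhere on $Z$ we have $X'=\hat X'$, and \eqref{pointwise} applies.

Let $a<b$ be the endpoints of a component of $[\min Z,\ell]\setminus Z$. On this component,
\[
X(v)>\hat X(v)=\min\{X(a)+(3-2u)(v-a),\ X(b)-u(b-v)\},
\]
where the second entry is omitted if $b\notin Z$. So Lemma \ref{tent} applies, with $m$ the point where the two entries agree, or $m=b$ if $b\notin Z$. With \eqref{super}, it gives
\[
3(\Lambda(b)-\Lambda(a))\ge\hat X(b)-\hat X(a)+2u(b-a).
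\]
Summing over the components and integrating over $Z$, we get $3\Lambda(\ell)\ge\alpha+2u-O_u(\rho)$. By \eqref{super}, $D\ge(\alpha+5u)/3-O_u(\rho)$. Let $\rho\to0$ and then $u\to\beta$.
\end{proof}

\section{Sharpness of Theorem \ref{regular}}\label{sec-sharp}

The first example below adapts the familiar lattice construction for planar Furstenberg sets. The second modifies it so that the Hausdorff and packing dimensions of $A_z$ agree.

\begin{prop}\label{sharp}
Let $\gamma(s)=(s,s^2,\dots,s^d)$ on $I=[-1,1]$. Let $0<\beta<1$ and $\alpha_d(\beta)<\alpha\le d-1$. There are $F$ and $\A$ with $\dim_HF=\alpha$ and $\dim_HA_z=\beta$ for all $z\in F$, for which \eqref{sum} fails. If $\alpha>d-2+\beta$, one can also have $\dim_PA_z=\beta$ for all $z$.
\end{prop}

\begin{proof}
For $S\subset\mathbb N$, let $C(S)=\{\sum_{i\in S}\varepsilon_i2^{-i}:\varepsilon_i\in\{0,1\}\}$. We use the standard formulas (see \cite{BP})
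\[
\dim_H\prod_jC(S_j)=\liminf_{n\to\infty}\sum_j\frac{\#(S_j\cap[1,n])}n,\qquad\dim_PC(S)=\limsup_{n\to\infty}\frac{\#(S\cap[1,n])}n.
\]
Let $n_k=k!$. Unions over $k$ are taken over all large $k$, and intervals of digits consist of integers. In both examples $t=1$ and $A_z=A-x_1$ for a fixed set $A\subset[0,1]$. Thus points of $\Gamma(F,\A)$ satisfy
\[
y_1\in A,\qquad y_j=x_j+(y_1-x_1)^j.
\]

For the first assertion, let $K(\theta)=C(\bigcup_k(n_{k-1},\theta n_k])$. Since $\alpha>\alpha_d(\beta)$, we can write $\alpha=\sum_{j=1}^d\theta_j$, where $0<\theta_1\le\beta$ and
\[
\min\{1,\theta_1+(j-1)\beta\}\le\theta_j\le1.
\]
Take $F=K(\theta_1)\times\dots\times K(\theta_d)\times\{1\}$ and $A=K(\beta)$. The set $K(\theta)$ lies within $O(2^{-n_k})$ of $2^{-\lfloor\theta n_k\rfloor}\Z$. Every monomial of $(y_1-x_1)^j-y_1^j$ contains $x_1$. Hence, for $j\ge2$, $y_j-y_1^j$ lies within $O(2^{-n_k})$ of $2^{-\lfloor\theta_jn_k\rfloor}\Z$. Therefore
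\[
\dim_H\Gamma(F,\A)\le\beta+\sum_{j\ge2}\theta_j=\alpha+\beta-\theta_1.
\]

For the second assertion it suffices to treat $d=2$ and $\beta<\alpha\le1$. The general case follows by letting $x_3,\dots,x_d$ range over $[0,1]$. Choose a small $c>0$ and $\theta\in[\beta+c,1)$ such that
\[
\alpha=e+c^2,\qquad e=2c+(1-2c)\theta.
\]
Let $\ell_k=(k-2)!$. Let $J_k(\lambda)$ consist of the integers in $(n_{k-1},n_k]$ whose residue modulo $\ell_k$ lies in $[1,\lambda\ell_k]$. Put
\begin{gather*}
S_1=\bigcup_k\big(J_k(c)\cap[1,cn_k]\big),\qquad S_2=\bigcup_k\big(J_k(\theta)\cup(n_{k-1},2cn_k]\big),\\
A=C\Big(\bigcup_kJ_k(\beta)\Big),\qquad F=\{(x_1,w-x_1^2,1):x_1\in C(S_1),\ w\in C(S_2)\}.
\end{gather*}
Since $\ell_k=o(n_{k-1})$, we have $\dim_HA=\dim_PA=\beta$. The combined counting function of $S_1$ and $S_2$ equals $(\alpha+o(1))n_k$ at $n_k$. It grows at rate at least $1\ge\alpha$ on $(n_{k-1},2cn_k]$, and at average rate $\theta\le\alpha$ on $(2cn_k,n_k]$. Hence $\dim_HF=\alpha$.

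Fix $k$. Write $x_1=x'+x''+O(2^{-n_k})$, where $x'$ carries the first $n_{k-1}$ digits and $x''$ those in $(n_{k-1},n_k]$. Write $y_1=y'+y''+O(2^{-n_k})$ in the same way. Multiplying out in base $2^{\ell_k}$, we find
\begin{align*}
y_2-y_1^2+2x'y_1&=w-2x''y'-2x''y''+O(2^{-n_k})\\
&=a_0+\sum_{2cn_k\le i\ell_k<n_k}a_i2^{-i\ell_k}+O(n_k2^{-n_k}).
\end{align*}
Here $a_0\in2^{-\lceil2cn_k\rceil-\ell_k}\Z$, the other $a_i$ lie in $2^{-\lfloor\theta\ell_k\rfloor}\Z$, and all of them are $O(n_k)$. Since $\log n_k=o(\ell_k)$, there are $2^{(e+o(1))n_k}$ choices for these coefficients. There are $2^{o(n_k)}$ choices for $x'$, and $A$ is covered by $2^{(\beta+o(1))n_k}$ intervals of length $2^{-n_k}$. Thus
\[
\dim_H\Gamma(F,\A)\le e+\beta=\alpha+\beta-c^2.\qedhere
\]
\end{proof}

\end{document}
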